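\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\bc}{\beta_{\rm c}}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\B}{\mathrm B}
\newcommand{\CC}{\mathcal C}
\newcommand{\fq}{\mathfrak q}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Chemical distance near the threshold]{The chemical distance near the percolation threshold:\\ Euclidean limit shape and arithmetic oscillations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotics of the graph distance on the infinite cluster of slightly supercritical percolation on $\Z^d$, above the upper critical dimension. For nearest-neighbor bond percolation in $d\ge11$, the time constant in every direction is asymptotic to the same multiple of $(p-p_{\rm c})^{-1/2}$. The limit shape therefore becomes a Euclidean ball as $p\downarrow p_{\rm c}$. The proof also shows that the threshold of a slab of width $n$ exceeds $p_{\rm c}$ by order $n^{-2}$. For long-range percolation with kernel $|x|^{-s}$ and $d<s<\min\{d+1,4d/3\}$, at distance $\ep$ above the threshold, we show that the prefactor of $(\log|x|)^\Delta$ in the distance has order $\ep^{-1}(\log1/\ep)^{1-\Delta}$. It oscillates with the profile that Biskup and Krieger found at the opposite extreme of very high edge density.
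\end{abstract}

\maketitle

\section{Introduction and results}

Above its threshold, bond percolation on $\Z^d$ produces an infinite cluster whose graph distance, or chemical distance, is at large scales a deterministic norm (Antal and Pisztora~\cite{AP}, Garet and Marchand~\cite{GM1,GM2}). The norm is called the time constant and its unit ball the limit shape. Both are obtained by subadditivity, which says very little about what they are; see Auffinger, Damron and Hanson~\cite{ADH}. They are expected to simplify near the threshold. The time constant should diverge with a universal exponent, and the shape should forget the lattice and become round.

Long-range percolation has an analogue of the time constant, which Biskup and Krieger~\cite{BK} computed in the limit of high edge density. They asked about the other end of the parameter range, and about models that have an infinite cluster without containing all nearest-neighbor edges. In such models the other end is the critical point. In this paper we determine the behavior there, in the mean-field regime, for both the classical and the long-range model.

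The setting is as follows. Distinct $x,y\in\Z^d$ are joined by an open edge with probability
\begin{equation}
1-\exp\{-\beta\,\fq(x-y)\},
\end{equation}
independently for different pairs. With $|\cdot|$ the Euclidean norm, the \emph{nearest-neighbor model} has $\fq(x):=1_{\{|x|=1\}}$ and the \emph{long-range model} has $\fq(x):=|x|^{-s}$. We write $P_\beta$ for the law, $D(x,y)$ for the graph distance, $\bc$ for the threshold and $\CC_\infty$ for the infinite cluster, which is unique~\cite{AKN}. Throughout,
\begin{equation}
\ep:=\beta-\bc>0 .
\end{equation}

In the nearest-neighbor model, the time constant is the norm $\mu_\beta$ such that, a.s.\ on $\{0\in\CC_\infty\}$,
\begin{equation}\label{E:shape}
D(0,x)/\mu_\beta(x)\longrightarrow1\qquad\text{as }|x|\to\infty,\ x\in\CC_\infty;
\end{equation}
see~\cite{GM1,GM2}. Our main result is:

\begin{theorem}\label{thm-1}
Consider the nearest-neighbor model in $d\ge11$. There is $v_\star\in(0,\infty)$ such that
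\begin{equation}
\sqrt{\beta-\bc}\;\mu_\beta(u)\,\underset{\beta\downarrow\bc}\longrightarrow\,\frac1{v_\star}
\end{equation}
uniformly over unit vectors $u\in\R^d$. Equivalently, $(\beta-\bc)^{-1/2}\{x\colon\mu_\beta(x)\le1\}$ converges to the Euclidean ball of radius $v_\star$.
\end{theorem}

To our knowledge, neither the rounding of the shape nor an upper bound on $\mu_\beta$ of the correct order was known. The usual route to upper bounds is the renormalization of Grimmett and Marstrand~\cite{GrM}, and the obstacle is to locate the scale at which it starts to work. In terms of the threshold $\bc(n)$ of the slab $\Z^2\times[-n,n]^{d-2}$, the general estimate of Duminil-Copin, Kozma and Tassion~\cite{DKT} is $\bc(n)-\bc\le C(\log n)^{-1/2}$. Our construction works at the correct scale and gives:

\begin{corollary}\label{cor-1}
For the nearest-neighbor model in $d\ge11$ there are $c,C\in(0,\infty)$ such that $cn^{-2}\le\bc(n)-\bc\le Cn^{-2}$ for all large $n$.
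\end{corollary}

We turn to the long-range model with $d<s<2d$. Put $\gamma:=s/(2d)$ and $\Delta:=1/\log_2(1/\gamma)$. Biskup~\cite{B1} proved that $D(0,x)=(\log|x|)^{\Delta+o(1)}$ on the infinite cluster. With all nearest-neighbor edges present, Biskup and Lin~\cite{BL} and Biskup and Krieger~\cite{BK} refined this to an asymptotic of the form $\phi_\beta(|x|)(\log|x|)^\Delta$, with $\phi_\beta$ periodic in $\log\log|x|$. Let $\Psi\colon(0,\infty)\to(0,\infty)$ be the piecewise linear interpolation of the values
\begin{equation}
\Psi(\gamma^{-n})=2^n,\qquad n\in\Z .
\end{equation}
The main finding of~\cite{BK} is that, as $\beta\to\infty$, the distance at Euclidean separation $r$ approaches $\Psi\bigl((2d-s)\log r/\log\beta\bigr)$ in ratio. The same function appears at the critical point.

\begin{theorem}\label{thm-2}
Consider the long-range model with $d\ge1$ and $d<s<\min\{d+1,4d/3\}$. There are $c,C\in(0,\infty)$ and, for small $\ep$, numbers $\lambda_\beta\in[c\ep,C\ep]$ with the following property. Set
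\begin{equation}\label{E:L}
N:=\ep^{-\frac{4d-3s}{s-d}}\qquad\text{and}\qquad L_\beta(r):=\frac{\log N}{\lambda_\beta}\,\Psi\Bigl(\frac{(2d-s)\log r}{\log N}\Bigr).
\end{equation}
For each $\eta>0$ there is $\ep_0>0$ such that, for all $\beta\in(\bc,\bc+\ep_0)$,
\begin{equation}
P_\beta\biggl(\,\Bigl|\frac{D(0,x)}{L_\beta(|x|)}-1\Bigr|>\eta\,\bigg|\,0,x\in\CC_\infty\biggr)\,\underset{|x|\to\infty}\longrightarrow\,0 .
\end{equation}
\end{theorem}

The number $\lambda_\beta$ is the initial exponential growth rate of the expected volume of intrinsic balls; it is defined in \eqref{E:lambda}. Since $\Psi$ interpolates the strictly convex function $a\mapsto a^\Delta$, the ratio $\Psi(a)/a^\Delta$ is not constant. Hence:

\begin{corollary}
In the setting of Theorem~\ref{thm-2} and for $\ep$ small, the ratio $D(0,x)/(\log|x|)^\Delta$, conditioned on $0,x\in\CC_\infty$, has no limit in law as $|x|\to\infty$. With probability tending to one it lies between two constant multiples of $\ep^{-1}(\log1/\ep)^{1-\Delta}$.
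\end{corollary}

\section{Main ideas, connections and open questions}

\subsection{Heuristics}
Above the upper critical dimension, the intrinsic ball first grows like a slightly supercritical branching random walk. It survives with probability of order $\ep$. Given survival, its volume at time $t$ is about $\ep^{-2}\e^{\lambda t}$, with $\lambda$ of order $\ep$. In time $1/\ep$ a lineage moves a distance $\xi$, which is $\ep^{-1/2}$ in the nearest-neighbor model and $\ep^{-1/(s-d)}$ in the long-range model. A box of side $\xi$ holds about $\ep\xi^d$ vertices of $\CC_\infty$, so it has room for $\ep^3\xi^d$ pieces of size $\ep^{-2}$. This number diverges as $\ep\downarrow0$ when $d>6$, resp., $s<4d/3$.

A branching Brownian motion with growth rate $\lambda$ and diffusivity $\sigma^2$ spreads at speed $\sigma\sqrt{2\lambda}$ in every direction. Nearly this speed is already achieved with a large but bounded number of pieces per box, and so few pieces hardly notice one another. This explains Theorem~\ref{thm-1}.

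Two things are needed to turn the picture into a proof. The first is the exact asymptotic of the first moment up to times of order $1/\ep$. We obtain it at $\bc$ and carry it above $\bc$ by thinning (Section~\ref{sec-3}). The second is a way to restart the exploration indefinitely, although each new piece begins next to the previous one. For this we trade a small fraction of $\ep$ for sparse open segments of a large fixed length. Restarting at the far end of a segment costs only a small open triangle diagram. The segments are rare, but the resulting constant factor is lost once per long time interval and does not affect the speed (Section~\ref{sec-4}).

In the long-range model $\ep^3\xi^d$ is the number $N$ in \eqref{E:L}, and exponential growth ends at time $t_\star:=\lambda^{-1}\log N$. After that the dyadic mechanism of~\cite{B1} takes over. Two balls of volume $V(t)$ are joined by an edge up to separation $R(2t)=V(t)^{2/s}$, and so $V(2t)=\ep R(2t)^d$. The initial linear stretch of $\log V$ is thereby copied to every dyadic interval of times. This produces the piecewise linear function $\Psi$.

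\subsection{Remarks and connections}\ \smallskip

\noindent(1) \textsl{Distances at criticality}: At $\bc$, the limit law of the chemical distance and of the number of pivotal edges was found by Chatterjee, Chinmay, Hanson and Sosoe~\cite{CCHS2}. Lemma~\ref{L:crit} is a joint, spatially averaged version of their result, which we derive from their construction of the incipient infinite cluster~\cite{CCHS1}. The idea of factorizing at pivotal edges by means of that construction is theirs. Riccati equations of the kind used to identify the limit go back to Aizenman and Newman~\cite{AN}, and are central in Hutchcroft~\cite{H3}.

\smallskip\noindent(2) \textsl{Related methods and results}: Comparison with a branching process by a block argument goes back to Bramson, Durrett and Swindle~\cite{BDS}. The sprinkled segments are in the spirit of Aizenman and Grimmett~\cite{AG}. Slightly supercritical intrinsic balls were analyzed on the hypercube by van der Hofstad and Nachmias~\cite{HN}, and $t_\star$ is the analogue of the typical distance in a barely supercritical random graph~\cite{DKLP}. The recursion in Section~\ref{sec-5.2} adapts that of Trapman~\cite{T} and~\cite{B2,BK}. For rotational invariance of the chemical distance in random interlacements at low intensity, see~\cite{HLPS}.

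\smallskip\noindent(3) \textsl{Dimension}: The condition $d\ge11$ enters only through the results (I1--I4) quoted in Section~\ref{sec-3.2}. The rest of the proof needs just $d>6$.

\smallskip\noindent(4) \textsl{What remains open}: We expect $\lambda_\beta/\ep$ to converge in Theorem~\ref{thm-2}, but we do not prove it. For $4d/3<s<2d$ in low dimensions the exponential phase should be absent, and we have no prediction for the near-critical profile.

\section{Proof of Theorem~\ref{thm-1}: the first moment}\label{sec-3}

\subsection{Preliminaries}
This subsection applies to both models. Write $\jb x:=|x|\vee1$, $h:=\lceil1/\ep\rceil$, $\B(t):=\{x\colon D(0,x)\le t\}$ and
\[
g_{\beta,t}(x):=P_\beta\bigl(D(0,x)\le t\bigr),\qquad G_{\beta,t}:=\sum_xg_{\beta,t}(x),\qquad\tau(x):=P_{\bc}(0\lr x),\qquad\nabla:=\tau*\tau*\tau .
\]
We omit the subscript $\beta$ when $\beta=\bc+\ep$. By BK we mean the van den Berg--Kesten inequality~\cite{vdBK}.

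\begin{lemma}\label{L:basic}
(a) Let $\beta'\le\beta$. The probability that a given family of paths of length at most $t$ contains an open one is, under $P_\beta$, at most $(\beta/\beta')^t$ times its value under $P_{\beta'}$.

(b) For integers $t\ge k\ge1$ and $M\ge1$, the probability that $0$ and $x$ are joined by an open self-avoiding path with length in $(k,Mt]$ is at most $k\sum_{m=2}^{M+1}(g_{t+k}/k)^{*m}(x)$.
\end{lemma}

\begin{proof}
A sample of $P_{\beta'}$ is obtained from one of $P_\beta$ by retaining open edges independently, each with probability at least $\beta'/\beta$. This gives (a). For (b), let $n$ be the length of the path and define $m\in[2,M+1]$ by $(m-2)t+k\le n<(m-1)t+k$. Pick one time in each window $[it,it+k)$, $0\le i\le m-2$. The corresponding vertices cut the path into $m$ edge-disjoint pieces of length at most $t+k$. There are $k^{m-1}$ such sequences of vertices, so the Markov inequality and BK give the claim.
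\end{proof}

Both models satisfy the triangle condition $\nabla(0)<\infty$, by (I1) and \eqref{E:LRtau} below. Hence the expected cluster size is at most $C/\delta$ at $\bc-\delta$, while it is infinite at $\bc$~\cite{AN}. Lemma~\ref{L:basic} then yields, for integers $t\ge1$,
\begin{equation}\label{E:crude}
g_t\le\e^{C\ep t}\tau,\qquad G_t\le Ct\,\e^{C\ep t},\qquad G_{\bc,2t}\ge t .
\end{equation}
For the second bound take $\beta':=\bc(1-\frac1{2t})$ in (a). If the third failed, (b) with $k=t$ would make the critical expected cluster size finite. We also use the tree-graph bound
\begin{equation}\label{E:tree}
P\bigl(x,y\in\B(t)\bigr)\le\sum_wg_t(w)g_t(x-w)g_t(y-w),\qquad E|\B(t)|^2\le G_t^3,
\end{equation}
which follows from BK, with $w$ the last vertex of a geodesic to $y$ that lies on a given geodesic to $x$.

\subsection{Key proposition}\label{sec-3.2}
Until the end of Section~\ref{sec-4} we work with the nearest-neighbor model in $d\ge11$. Put $\xi:=\ep^{-1/2}$ and $\Lambda_R:=[-R,R]^d\cap\Z^d$. We rely on the following results.
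\begin{enumerate}
\item[(I1)] $|x|^{d-2}\tau(x)\to A\in(0,\infty)$ as $|x|\to\infty$ (Hara~\cite{Ha}, Fitzner and van der Hofstad~\cite{FH}). In particular, $\tau*\tau(x)\le C\jb x^{4-d}$ and $\nabla(x)\le C\jb x^{6-d}$.
\item[(I2)] $P_{\bc-\delta}(0\lr x)\le C\jb x^{2-d}\e^{-c\sqrt\delta|x|}$ for $0\le\delta\le\bc/2$ (Hutchcroft, Michta and Slade~\cite{HMS}).
\item[(I3)] $P_{\bc}(0\lr\Lambda_R^{\rm c})\le CR^{-2}$ (Kozma and Nachmias~\cite{KN2}).
\item[(I4)] There is a probability measure $\nu$ such that, for each cylinder event $F$,
\[
P_{\bc}\bigl(F\,\big|\,0\lr V_n\text{ in }\Z^d\smallsetminus\mathcal D_n\bigr)\longrightarrow\nu(F)
\]
for all sequences of sets $V_n,\mathcal D_n\subseteq\Z^d$ such that $\operatorname{dist}(0,V_n\cup\mathcal D_n)\to\infty$ and the conditioning event has positive probability (Chatterjee, Chinmay, Hanson and Sosoe~\cite{CCHS1}).
\end{enumerate}
From (I3), Lemma~\ref{L:basic}(a), \eqref{E:tree} and Cauchy--Schwarz we get, both at $\bc$ and at $\bc+\ep$,
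\begin{equation}\label{E:exit}
\ep\,E\bigl[\,|\B(T/\ep)|\,;\ \B(T/\ep)\not\subseteq\{|x|\le R\xi\}\bigr]\le C_T/R .
\end{equation}
The goal of this section is:

\begin{proposition}\label{P:first}
There are $b,\sigma,\lambda_0\in(0,\infty)$ such that, for each $T>0$, the measures $\ep\sum_xg_{T/\ep}(x)\delta_{x/\xi}$ converge as $\ep\downarrow0$, weakly and with all exponential moments, to the measure with density
\[
y\mapsto\frac1b\int_0^T\e^{\lambda_0t}\varphi_t(y)\,\dd t,\qquad\text{where}\quad\varphi_t(y):=(2\pi\sigma^2t)^{-d/2}\e^{-|y|^2/(2\sigma^2t)}.
\]
\end{proposition}

\subsection{The critical first moment}
In this subsection all probabilities are taken at $\bc$, and $\ep$ is only a scaling parameter. If $x\lr y$, let $H(x,y)$ be the number of edges pivotal for this connection and set
\[
Z(x,y):=\bigl(\ep D(x,y),\,\ep H(x,y),\,(y-x)/\xi\bigr).
\]
We denote the coordinates by $(t,t',y)$. Test functions $f$ are continuous with compact support in $[0,\infty)^2\times\R^d$, and $f(Z(x,y)):=0$ if $x$ and $y$ are not connected. Define $m_\ep(f):=\ep\sum_xEf(Z(0,x))$. By (I1),
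\begin{equation}\label{E:ball}
\ep\,\sup_w\sum_{|x|\le K\xi}\tau(x-w)\le CK^2,\qquad K\ge1.
\end{equation}
So the $m_\ep$ are vaguely precompact. Fix a sequence $\ep\downarrow0$ along which $m_\ep\to m$. Since $H\le D$ and $E[D(0,x);0\lr x]\le\tau*\tau(x)$, no mass escapes in the first two coordinates while $y$ is bounded. Thus, using also \eqref{E:crude},
\begin{equation}\label{E:marg}
m\text{ has $y$-marginal }A|y|^{2-d}\dd y\qquad\text{and}\qquad m(t\le T)\le CT .
\end{equation}
Below, sums over $x$ are restricted to $|x|\le K\xi$, with $K$ determined by the test functions.

For $R<R'$ let $\mathcal B$ be the cylinder event that there are no two edge-disjoint open paths from $\Lambda_R$ to $\Lambda_{R'}^{\rm c}$. Suppose two such paths exist and $x\lr\Lambda_R$. Follow an open path from $x$ until it meets $\Lambda_R$ or one of the two paths, and continue along the latter. This connects $x$ to $\Lambda_R$ disjointly from the other path. By BK, (I3) and \eqref{E:ball},
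\begin{equation}\label{E:neck}
\ep\sum_xP(x\lr\Lambda_R,\,\mathcal B^{\rm c})\le CK^2|\Lambda_R|^2(R'-R)^{-2}.
\end{equation}
On $\mathcal B\cap\{\Lambda_R\lr\Lambda_{R'}^{\rm c}\}$, Menger's theorem gives a set $U$ with $\Lambda_R\subseteq U\subseteq\Lambda_{R'}$ that is left by exactly one open edge, the \emph{bottleneck}. A self-avoiding open path from $\Lambda_R$ to $x\notin\Lambda_{R'}$ stays in $U$ until it crosses the bottleneck, and it never returns.

\begin{lemma}\label{L:mix}
For each test function $f$ and cylinder event $F$, $\ \ep\sum_xE[f(Z(0,x));F]\to\nu(F)\,m(f)$.
\end{lemma}

\begin{proof}
For $x\notin\Lambda_{R'}$, let $\mathcal D$ be the cluster of $x$ in $\Z^d\smallsetminus\Lambda_R$ and reveal all edges touching $\mathcal D$. Let $V$ be the set of vertices of $\Lambda_R$ joined to $\mathcal D$ by an open edge. The unrevealed edges keep their law, and $0\lr x$ if and only if $0\lr V$ in $\Z^d\smallsetminus\mathcal D$. By (I4), the conditional probability of $F$, given the revealed edges and $0\lr x$, is within $\eta$ of $\nu(F)$ once $R$ is large.

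Let $\widetilde Z$ be $Z(0,x)$ with its first two coordinates computed for the connection from $x$ to the set $\Lambda_R$. It is determined by the revealed edges. On $\mathcal B\cap\{0\lr x\}$ it differs from $Z(0,x)$ by $O_{R'}(\ep)$, because of the bottleneck. Now use \eqref{E:neck} and let $\ep\downarrow0$, $R'\to\infty$ and $\eta\downarrow0$, in this order.
\end{proof}

If $v\lr x$, let $w(v,x)$ be one plus the distance from $v$ to the first pivotal edge of this connection, or to $x$ if there is none. Orient the pivotal edges $(u,v)$ for $0\lr x$ from $0$ to $x$. Then
\begin{equation}\label{E:sums}
\sum_{(u,v)\text{ pivotal}}1=H(0,x),\qquad\sum_{(u,v)\text{ pivotal}}w(v,x)=D(0,x)+1-w(0,x).
\end{equation}
We have $w(v,x)\le|S(v)|$, where $S(v)$ consists of $v$ and the vertices joined to it by two edge-disjoint open paths. If $z\in S(v)$ and $v\lr x$, consider the vertex where a path from $x$ first meets these two paths. BK and \eqref{E:ball} give
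\begin{equation}\label{E:sausage}
\ep\sum_xP\bigl(z\in S(v),\,v\lr x\bigr)\le CK^2\,\tau(z-v)\,(\tau*\tau)(z-v),
\end{equation}
which is summable in $z$.

\begin{lemma}\label{L:factor}
There is $b\in[0,\infty)$, not depending on the subsequence, such that for all test functions $f_1,f_2$,
\begin{equation}\label{E:factor}
\ep^2\sum_xE\sum_{(u,v)\text{\rm\ pivotal}}f_1\bigl(Z(0,u)\bigr)f_2\bigl(Z(v,x)\bigr)w(v,x)\longrightarrow b\,m(f_1)m(f_2).
\end{equation}
The same holds with $w$ replaced by $1$ and $b$ by a constant $b'$. If $b>0$, then $b'>0$.
\end{lemma}

\begin{proof}
Translate $u$ to the origin, close the pivotal edge and condition on the cluster of the origin. With $p_{\rm c}:=1-\e^{-\bc}$, the left side of \eqref{E:factor} becomes
\[
\frac{p_{\rm c}}{1-p_{\rm c}}\,\ep^2\sum_{|v|=1}\sum_{x,y}E\Bigl[f_1\bigl(Z_\omega(y,0)\bigr)\,f_2\bigl(Z_{\omega'\smallsetminus\CC}(v,x)\bigr)\,w_{\omega'\smallsetminus\CC}(v,x)\Bigr].
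\]
Here $\omega,\omega'$ are independent configurations, $\CC$ is the cluster of $0$ in $\omega$, and $\omega'\smallsetminus\CC$ is $\omega'$ with the vertices of $\CC$ deleted. We make three changes. Each causes an error at most $\eta\,C(f_1,f_2)$, with parameters that depend only on $\eta>0$.

First replace $w$ by $w\wedge|\Lambda_r|$. The difference is at most $|S_{\omega'}(v)\smallsetminus\Lambda_r|$, so the error is small for large $r$ by \eqref{E:sausage}.

Next replace $\CC$ by $\CC\cap\Lambda_R$. Both $Z$ and $w$ are determined by the set of open self-avoiding paths from $v$ to $x$. So nothing changes unless such a path in $\omega'$ visits some $z\in\CC\smallsetminus\Lambda_R$. By the tree-graph bound in $\omega$, BK in $\omega'$ and \eqref{E:ball}, the error is at most a constant times $|\Lambda_r|\sum_{|v|=1}\sum_{z\notin\Lambda_R}(\tau*\tau)(z)\tau(z-v)$. This is small for large $R$.

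Finally, for large $R'$, use \eqref{E:neck} to restrict both $\omega$ and $\omega'$ to $\mathcal B$. The terms with $x$ or $y$ in $\Lambda_{R'}$ contribute $O(\ep)$. In the other terms, the bottleneck in $\omega$ makes $\CC\cap\Lambda_R$ a function of the edges touching $\Lambda_{R'}$. Given $v\lr x$ in $\omega'$, the bottleneck in $\omega'$ shows that these edges of $\omega,\omega'$ also decide whether the connection survives the deletion of $\CC\cap\Lambda_R$. If it does, they determine the new value of $w$, and $Z$ changes by $O_{R'}(\ep)$.

The summand has thus become $E[f_1(Z_\omega(y,0))f_2(Z_{\omega'}(v,x))\,\Phi_v(\omega,\omega')]$, with $\Phi_v$ a function of finitely many edges. By Lemma~\ref{L:mix} and reflection symmetry, the whole expression converges to $b_\eta\,m(f_1)m(f_2)$, where $b_\eta$ depends only on $\nu$ and the $\Phi_v$. As $m\ne0$, the numbers $b_\eta$ converge when $\eta\downarrow0$, and \eqref{E:factor} follows. The proof for $b'$ is the same. If $b'=0$, the first of the three changes shows that $b=0$.
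\end{proof}

\begin{lemma}\label{L:crit}
There are $\rho,\sigma\in(0,\infty)$ such that $m_\ep\to b^{-1}\dd t\,\delta_{\rho t}(\dd t')\,\varphi_t(y)\dd y$ as $\ep\downarrow0$.
\end{lemma}

\begin{proof}
Lemma~\ref{L:factor} states vague convergence of two measures on pairs $(z_1,z_2)$. Integrate $f(z_1+z_2)$ against them, for a test function $f$. This function is not compactly supported in the spatial variables, but by \eqref{E:sums} and \eqref{E:exit} the pivotal edges with $|u|>R\xi$ contribute only $O(1/R)$. We have $Z(0,u)+Z(v,x)=Z(0,x)+o(1)$, and the term $w(0,x)$ in \eqref{E:sums} is negligible by \eqref{E:sausage}. Therefore
\[
t\,m=b\;m*m\qquad\text{and}\qquad t'\,m=b'\;m*m .
\]
By \eqref{E:marg}, $t\,m\ne0$. So $b,b'>0$, and $t'=\rho t$ holds $m$-a.e.\ with $\rho:=b'/b$.

For $a>0$ put $\hat m(a,k):=\int\e^{-at+{\rm i}k\cdot y}\dd m$. This is finite by \eqref{E:marg} and real by symmetry, and it solves $\partial_a\hat m=-b\,\hat m^2$ on $(0,\infty)$. Hence $\hat m(a,k)=[b(a+\psi(k))]^{-1}$ for some $\psi(k)\in[0,\infty]$. As $a\downarrow0$, this increases to $1/(b\psi(k))$. It also converges, as a distribution, to the Fourier transform of $A|y|^{2-d}$, which is a positive multiple of $|k|^{-2}$. So $\psi(k)=\sigma^2|k|^2/2$ a.e., with $\sigma$ determined by $A$ and $b$. This identifies $m$, independently of the subsequence.
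\end{proof}

\subsection{Crossing the threshold}

\begin{proof}[Proof of Proposition~\ref{P:first}]
Let $\omega$ have law $P_{\bc+\ep}$. Obtain a critical $\omega'\subseteq\omega$ by retaining open edges independently with probability $r=1-\kappa_0\ep+O(\ep^2)$, where $\kappa_0>0$. Primes refer to $\omega'$, and $D:=D(0,x)$. Fix $T$ and $L$ and write $E^*[\,\cdot\,]:=\ep\sum_xE[\,\cdot\,;D\le T/\ep]$, so that $E^*1\le C_T$.

Let $\pi$ be the first geodesic from $0$ to $x$ in a fixed ordering of paths. Call an edge of $\pi$ \emph{exposed} if it lies on no open cycle of length at most $L$. Let $Y$ be the number of exposed edges, and $X$ the number of exposed edges whose closure preserves $D\le T/\ep$. An edge counted in $X$ is bypassed by an open path of length at most $T/\ep$ that meets $\pi$ only at its two ends. These ends and the initial vertex of the edge split the resulting cycle into three arcs, one of which is longer than $L/3$. By BK and Lemma~\ref{L:basic}(a),
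\[
E^*[\ep X]\le\delta_L:=C_T\,(\tau_L*\tau*\tau)(0),
\]
where $\tau_L(y)$ is the critical probability of an open self-avoiding path from $0$ to $y$ longer than $L/3$. Critical clusters are finite, so $\delta_L\to0$ as $L\to\infty$ by dominated convergence. In $\omega'$, the same diagram, with no restriction on the length of the bypass, bounds the number $Y'-H'$ of exposed edges that are not pivotal.

Given $\omega$, the path $\pi$ is retained with probability at least $c_T>0$, and then $\pi'=\pi$. Conditionally on this, $Y'\ge Y$ and the mean of $Y'-Y$ is $O(TL)$. By Lemma~\ref{L:crit} and \eqref{E:exit}, $\ep|H'-\rho D'|$ has vanishing integral over $\{D'\le T/\ep\}$. Consequently,
\begin{equation}\label{E:LLN}
\limsup_{\ep\downarrow0}E^*\bigl[\ep|Y-\rho D|\bigr]\le C_T\delta_L .
\end{equation}

Now let $f$ be continuous with compact support in $[0,T)\times\R^d$, and condition on $\omega$ with $D\le T/\ep$. With probability $r^Y$ all exposed edges are retained. In that case the mean number of deleted edges of $\pi$ is $O(T)$. Except with probability $O(TL\ep)$, each of them can be replaced by the rest of a short cycle, so $\ep(D'-D)\to0$ in probability. If instead an exposed edge is deleted, then $D'>T/\ep$, unless this edge is counted in $X$. Hence
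\[
E\bigl[f(\ep D',x/\xi)\,\big|\,\omega\bigr]=r^Yf(\ep D,x/\xi)+O(\ep X)+o(1).
\]
When $D>T/\ep$, the left side vanishes. Apply $E^*$, use \eqref{E:LLN} and let $\ep\downarrow0$ and then $L\to\infty$. With $\lambda_0:=\kappa_0\rho$, Lemma~\ref{L:crit} gives
\[
E^*\bigl[\e^{-\lambda_0\ep D}f(\ep D,x/\xi)\bigr]\longrightarrow\frac1b\int f(t,y)\varphi_t(y)\,\dd t\,\dd y .
\]
As $T$ and $f$ are arbitrary, this proves vague convergence. Lemma~\ref{L:basic}(a) and (I2), with $\delta$ a large multiple of $\ep$, give $g_{T/\ep}(x)\le C_{T,K}\jb x^{2-d}\e^{-K|x|/\xi}$ for every $K$. This supplies tightness and the convergence of exponential moments.
\end{proof}

\section{Proof of Theorem~\ref{thm-1}: the speed}\label{sec-4}

We prove the theorem with $v_\star:=\sigma\sqrt{2\lambda_0}$. Pointwise convergence of norms is uniform on the sphere, so the direction $u$ may be kept fixed.

\subsection{Lower bound}
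Put $k:=\sqrt{2\lambda_0}/\sigma$ and let $T\ge1$ be an integer. By Proposition~\ref{P:first}, for small $\ep$,
\[
h^{-1}\sum_yg_{(T+1)h}(y)\,\e^{k\,u\cdot y/\xi}\le C\e^{2\lambda_0T},
\]
with $C\ge1$ independent of $T$. Lemma~\ref{L:basic}(b) now gives
\[
P_\beta\bigl(D(0,x)\le MTh\bigr)\le h(M+1)\bigl(C\e^{2\lambda_0T}\bigr)^{M+1}\e^{-k\,u\cdot x/\xi}.
\]
Let $x\to\infty$ in direction $u$. Since $P_\beta(0,x\in\CC_\infty)$ is bounded away from zero, \eqref{E:shape} yields $\mu_\beta(u)\ge Thk/[\xi(2\lambda_0T+\log C)]$. Taking $\ep\downarrow0$ and then $T\to\infty$, we get $\liminf\sqrt\ep\,\mu_\beta(u)\ge k/(2\lambda_0)=1/v_\star$.

\subsection{The exploration}
For $x\in\Z^d$, the \emph{segment at $x$} is the straight path from $x$ to $\hat x:=x+Le_1$.

\begin{lemma}\label{L:sprinkle}
For all $L\ge1$ and $\eta>0$ there is $\kappa>0$ such that, for small $\ep$, $P_{\bc+(1+\eta)\ep}$ stochastically dominates the union of a sample $\omega$ of $P_{\bc+\ep}$ with independent segments, each open with probability $\kappa\ep$.
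\end{lemma}

\begin{proof}
A non-trivial increasing event on $L$ edges has a configuration with a pivotal edge. By Russo's formula, raising $\beta$ by $\delta$ raises its probability by at least $c_L\delta$. Opening all $L$ edges at once with probability $c_L\delta$ raises it by no more than that. So the first operation dominates the second. The segments at the points $x$ with $x_1$ in a given residue class modulo $L$ are edge-disjoint. Treat the $L$ classes in turn, with $\delta:=\eta\ep/L$.
\end{proof}

Fix $v<v_\star$, $\eta>0$ and orthogonal unit vectors $u,u^\perp$. Choose $L$ with $\nabla(Le_1)\le1/400$ and take $\kappa$ from Lemma~\ref{L:sprinkle}. For $T\ge6/v$, put $t:=\lfloor T/\ep\rfloor$ and $g:=g_t$. The \emph{sites} are the points
\[
z_{n,j}:=\xi\,(nTv\,u+3j\,u^\perp),\qquad n\ge0,\quad|j|\le n,\quad j\equiv n\ ({\rm mod}\ 2),
\]
and the \emph{children} of $z_{n,j}$ are $z_{n+1,j\pm1}$. Distinct sites are at least $6\xi$ apart. For a child $z'$ of $z$ set
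\[
M(a):=\sum_{x\colon|x-z'|\le\xi}g(x-a).
\]
By Proposition~\ref{P:first}, $\ep M(a)$ is uniformly close to a positive continuous function of $(z'-a)/\xi$. For $|a-z|\le2\xi$, this function is at least $\exp\{(\lambda_0-v^2/(2\sigma^2))T-o(T)\}$, which diverges with $T$. We may thus fix $T$, as large as we wish, so that for small $\ep$
\begin{equation}\label{E:M}
\kappa\,\ep M(a)\ge40\qquad\text{whenever }|a-z|\le2\xi .
\end{equation}
Next fix $R\ge Tv+10$ so that the bound in \eqref{E:exit} is at most $2/\kappa$. One more large constant, $K$, is chosen later. From now on $C$ may depend on all these parameters except $K$, and $C_K$ also on $K$. In particular, $g\le C\tau$ and $M(y)\le G_t\le C/\ep$ for all $y$.

A \emph{seed set} for a site $z$ is a set $\mathcal A$ of $\lceil K/\ep\rceil$ vertices within distance $2\xi$ of $z$ such that
\begin{equation}\label{E:energy}
\sum_{a,a'\in\mathcal A,\ a\ne a'}|a-a'|^{4-d}\le\ep^{-3/4}.
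\end{equation}
Seed sets exist, because for a uniformly random choice the sum has mean $O(\xi^{8-d})=O(\ep^{-1/2})$. The \emph{load} of a set $S\subseteq\Z^d$ on a vertex $a$ is
\[
U_S(a):=\sum_{y\in S\colon|y-a|\le\xi}g(y-a),
\]
and $U_S(\mathcal A)$ is the average of $U_S(a)$ over $a\in\mathcal A$.

We reveal $\omega$ gradually. At each moment there is a finite explored set of vertices. We know the edges of $\omega$ touching it and the segments at its vertices, and nothing else. To \emph{grow} a seed $a$, form a configuration that agrees with $\omega$ on the unrevealed edges and is sampled afresh on the revealed ones. Let $\B^a$ be the intrinsic ball of radius $t$ about $a$ in this configuration, restricted to $\{|x-a|\le R\xi\}$. Then add $\B^a$ to the explored set. The auxiliary configuration has law $P_{\bc+\ep}$ and is independent of all that was revealed before. So the successive balls, together with the edges touching them, are independent. An open path in $\B^a$ that avoids the previously explored set is open in $\omega$.

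A \emph{step} at a site $z$ with seed set $\mathcal A$ consists of growing all $a\in\mathcal A$. Let $S$ be the explored set before the step and $S':=\bigcup_{a\in\mathcal A}\B^a$. The step \emph{succeeds} if:
\begin{enumerate}
\item[(i)] $|S'|\le K^2\ep^{-2}$;
\item[(ii)] $U_{S'}(\mathcal A^*)\le\ep^{1/4}$ for each seed set $\mathcal A^*$ already assigned to another site;
\item[(iii)] for each child of $z$ there is a seed set $\mathcal A'$ with $U_{S\cup S'}(\mathcal A')\le1/10$, all of whose vertices are joined to $\mathcal A$ by paths of length at most $t+L$ that are open in the union of $\omega$ and the open segments.
\end{enumerate}
Each site will be assigned at most one seed set.

\begin{proposition}\label{P:step}
Suppose that $U_S(\mathcal A)\le1/9$ and that $S$ has at most $C_K\ep^{-2}$ vertices within distance $3R\xi$ of $z$. Then, given the past, the step fails with probability at most $C/K+o(1)$ as $\ep\downarrow0$.
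\end{proposition}

\begin{proof}
Since $E|S'|\le|\mathcal A|G_t$, condition (i) fails with probability at most $C/K$. If $y$ is at distance at least $\xi$ from $\mathcal A$, then
\begin{equation}\label{E:far}
EU_{S'}(y)\le\sum_{a\in\mathcal A}g*g(y-a)\le C_K\,\xi^{6-d}\le C_K\,\ep^{1/2}.
\end{equation}
Only boundedly many other sites are within reach of $S'$, so (ii) fails with probability $o(1)$. It remains to verify (iii) for a given child $z'$.

\emph{Candidates.} For each $x\in\B^a$ select a shortest path from $a$ to $x$ in $\B^a$. Call $x$ a \emph{candidate} of $a$ if $|x-z'|\le\xi$, the path avoids $S$, and $U_{\B^a}(\hat x)\le1/20$. At least half of the seeds have $U_S(a)\le2/9$. We claim that each such seed has on average at least $M(a)/4$ candidates. Starting from $M(a)$, there are three losses.

The spatial restriction in the definition of $\B^a$ loses at most $M(a)/20$, by \eqref{E:exit}, \eqref{E:M} and the choice of $R$.

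By BK, the paths meeting $S$ lose at most $\sum_{y\in S,\,|y-a|\le R\xi}g(y-a)M(y)$. For a small fixed $\theta\in(0,1)$ we have $M(y)\le2M(a)$ when $|y-a|\le\theta\xi$, so these $y$ contribute at most $\frac49M(a)$. The others contribute at most $C_K\ep^{-2}(\theta\xi)^{2-d}G_t=o(1/\ep)$.

By the Markov inequality and \eqref{E:tree}, the condition on the load loses at most
\[
20\sum_{y\in\Z^d}g(y)\,(g*g)(y+Le_1)\,M(a+y).
\]
For fixed $y$ we have $M(a+y)/M(a)\to1$. Also $\limsup_{\ep\downarrow0}g(y)\le\tau(y)$, because $g(y)\le g_n(y)+C\tau_{3n}(y)$ for every fixed $n$. By dominated convergence, the loss is at most $(20\nabla(Le_1)+o(1))M(a)\le(\frac1{20}+o(1))M(a)$. Note that this bound carries no $T$-dependent factor, which is why $L$ could be chosen before $T$. The claim follows.

The numbers of candidates of different seeds are independent, with second moments at most $G_t^3\le C\ep^{-3}$. By \eqref{E:M}, their sum has mean at least $5K/(\kappa\ep^2)$. By Chebyshev's inequality, it exceeds $3K/(\kappa\ep^2)$ with probability at least $1-C/K$.

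\emph{Interactions.} Discard a candidate $x$ of $a$ if its path meets some $\B^{a'}$ with $a'\ne a$. Discard it also if the load of $S\cup\bigcup_{a'\ne a}\B^{a'}$ on $\hat x$ exceeds $1/20$. By independence, BK and \eqref{E:energy}, the first rule discards on average at most
\[
G_t\sum_{a\ne a'}g*g(a-a')\le C\ep^{-7/4}
\]
candidates. For the second rule use \eqref{E:far}, together with $g(x-a)\le C\xi^{2-d}$ for $|x-z'|\le\xi$. The mean number it discards is at most
\[
20|\mathcal A|\,\bigl(G_t\cdot C_K\ep^{1/2}+C\xi^{2-d}\cdot C_K\ep^{-2}\,G_t\bigr)=O(\ep^{-3/2}).
\]
So with probability $1-C/K-o(1)$, at least $2K/(\kappa\ep^2)$ candidates remain. They are distinct and lie outside $S$. Their paths are open in $\omega$, and they satisfy $U_{S\cup S'}(\hat x)\le1/10$.

\emph{New seeds.} The segments at vertices outside $S$ are independent of the past and of the balls. Hence, with probability $1-o(1)$, at least $\lceil K/\ep\rceil$ remaining candidates have an open segment. Let $\mathcal A'$ consist of that many endpoints $\hat x$.

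It remains to check \eqref{E:energy}. We bound the sum by that over all pairs of distinct vertices of $S'\smallsetminus S$ that lie within distance $\xi$ of $z'$ and have open segments. Separating pairs from one ball and pairs from two balls, and using \eqref{E:tree} for the former, the mean is at most
\[
(\kappa\ep)^2\Bigl(|\mathcal A|\,G_t\sum_y(g*g)(y)\jb y^{4-d}+C|\mathcal A|^2\,\xi^{2(2-d)}\,\xi^{d+4}\Bigr).
\]
The sum over $y$ is at most $C\sum_{|y|\le\xi}\jb y^{8-2d}+G_t^2\xi^{4-d}\le C\xi$. The mean is therefore $O(\xi)=o(\ep^{-3/4})$, and the Markov inequality completes the proof.
\end{proof}

\subsection{Upper bound}

\begin{proof}[Proof of Theorem~\ref{thm-1}]
Assign a seed set $\mathcal A_0$ to $z_{0,0}$ and visit the sites in lexicographic order of $(n,j)$. Perform a step at a site if it has a seed set and no earlier step within distance $5R\xi$ has failed. After a success, assign the sets from (iii) to those children that have none yet.

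When a step is performed, only boundedly many earlier steps can have explored within distance $3R\xi$ of its site, and all of them succeeded. By (i), the explored set obeys the size bound of Proposition~\ref{P:step}. By (ii) and (iii), the load on the seeds is at most $1/10+C\ep^{1/4}\le1/9$. So the proposition applies.

Given $\delta>0$, we may therefore choose $K$, and then $\ep$ small, so that each step fails with conditional probability at most $\delta$. The failures are then dominated by independent marks of density $\delta$ on the sites. Along an oriented path from $z_{0,0}$ that has no mark within distance $5R\xi$, every step is performed and succeeds. The events that a site has no mark within this distance have a range of dependence, in terms of $(n,j)$, that does not depend on $K$ or $\ep$. By Liggett, Schonmann and Stacey~\cite{LSS}, an infinite such path exists with positive probability if $\delta$ is small.

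Put $\beta_+:=\bc+(1+\eta)\ep$. By Lemma~\ref{L:sprinkle}, with positive $P_{\beta_+}$-probability there are vertices $x_n$ with
\[
|x_n-nTv\xi u|\le(3n+2)\xi\qquad\text{and}\qquad D(\mathcal A_0,x_n)\le n(t+L),\qquad n\ge1 .
\]
By \eqref{E:shape}, some $u'$ with $|u'-u|\le3/(Tv)$ has $\mu_{\beta_+}(u')\le(t+L)/(Tv\xi)$. Apply this to all $u$ in a finite $\eta$-net of the unit sphere. The maximum $\bar\mu$ of $\mu_{\beta_+}$ on the sphere then satisfies
\[
\bar\mu\le\frac{1+o(1)}{v\sqrt\ep}+\Bigl(\eta+\frac3{Tv}\Bigr)\bar\mu .
\]
Letting $\ep\downarrow0$, $T\to\infty$, $\eta\downarrow0$ and $v\uparrow v_\star$ gives the matching upper bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-1}]
With $u:=e_1$ and $u^\perp:=e_2$, the paths constructed above stay within distance $C\xi$ of the plane spanned by these vectors. This gives the upper bound. For the lower bound, repeat the proof of Lemma~\ref{L:basic}(b) inside the slab, with $t=k=h$. The expected cluster size in the slab is finite as soon as $h^{-1}\sum_xg_{2h}(x-a)$, summed over $x$ in the slab, is bounded by a number less than one for all $a$ in the slab. By \eqref{E:crude} and (I1), this quantity is at most $C\ep n^2$.
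\end{proof}

\section{Proof of Theorem~\ref{thm-2}: lower bound}

From now on we consider the long-range model, with $\alpha:=s-d<\min\{1,d/3\}$. Put
\[
\ell:=\log(1/\ep),\qquad\xi:=\ep^{-1/\alpha},\qquad\text{so that}\qquad N=\ep^3\xi^d .
\]
The symbol $o(1)$ refers to $\ep\downarrow0$. Hutchcroft~\cite{H2} proved that, for $\alpha<1$,
\begin{equation}\label{E:LRtau}
\tau(x)\le C\jb x^{\alpha-d}.
\end{equation}
Hence $\nabla(x)\le C\jb x^{3\alpha-d}$. The triangle condition implies~\cite{BA,H1} that the cluster $\CC$ of the origin obeys
\begin{equation}\label{E:tail}
P_\beta(|\CC|\ge n)\le C(n^{-1/2}+\ep).
\end{equation}

\subsection{The exponential phase}
Define
\begin{equation}\label{E:lambda}
t_\circ:=h\lceil\sqrt\ell\,\rceil,\qquad\lambda=\lambda_\beta:=\frac1{t_\circ}\log\frac{G_{t_\circ}}h,\qquad t_\star:=\frac{\log N}\lambda .
\end{equation}
By \eqref{E:crude}, $0<\lambda\le C\ep$ for small $\ep$.

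\begin{proposition}\label{P:exp}
We have $\lambda\ge c\ep$, and $G_t=\ep^{-1+o(1)}\e^{\lambda t}$ uniformly in $h\le t\le t_\star$.
\end{proposition}

Let $Q:=g_{t_\circ}/G_{t_\circ}$, a probability distribution on $\Z^d$. By Lemma~\ref{L:basic}(b), the probability of an open self-avoiding path from $0$ to $x$ with length in $(h,t]$ is at most
\begin{equation}\label{E:chain}
h\sum_{2\le m\le t/(t_\circ-h)+2}\e^{\lambda t_\circ m}Q^{*m}(x).
\end{equation}
The term with $m=1$ would be $g_{t_\circ}$, and so it bounds $g_h$. For $t=O(\ell/\ep)$, every weight $\e^{\lambda t_\circ m}$ here is at most $\ep^{-o(1)}\e^{\lambda t}$. Hence
\begin{equation}\label{E:Gup}
G_t\le\ep^{-1-o(1)}\e^{\lambda t},\qquad t=O(\ell/\ep).
\end{equation}
For a bound in the other direction we use the following variant of the Aizenman--Newman differential inequality.

\begin{lemma}\label{L:russo}
For $\beta'\in[\bc,\beta]$ and integers $t,t'\ge h$ with $t+t'=O(\ell/\ep)$, the lower derivative in $\beta'$ satisfies
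\[
\partial_{\beta'}G_{\beta',t+t'+1}\ge c\,G_{\beta',t}\,G_{\beta',t'}-\ep^{-2-o(1)}\e^{\lambda(t+t')}\bigl(\ep+N^{-1}\e^{\lambda(t+t')}\bigr).
\]
\end{lemma}

\begin{proof}
We have $Q(x)\le\ep^{1-o(1)}\jb x^{\alpha-d}$ and $\sum Q=1$. Splitting at $|x|=\xi$ gives $\|Q\|_{m/(m-1)}\le\ep^{-o(1)}(\ep+\xi^{-d/m})$ for each fixed $m\ge2$. By Young's inequality,
\begin{equation}\label{E:young}
\|Q^{*m}\|_\infty\le\ep^{-o(1)}(\ep^m+\xi^{-d}).
\end{equation}
The left side is non-increasing in $m$, so it is at most $\ep^{-o(1)}\xi^{-d}$ uniformly in $m\ge d/\alpha$.

Fix $r\ne0$ and write $v:=u+r$. Suppose that $u\in\B(t)$ and that $v$ is joined to $x$ by an open path of length at most $t'$ that avoids $\B(t+t'+1)$. Then $\{u,v\}$ is closed and pivotal for $D(0,x)\le t+t'+1$. Given $\B(t+t'+1)$, the path may be sought in an independent configuration. By Russo's formula, the derivative is at least $\fq(r)(G_{\beta',t}G_{\beta',t'}-\mathcal E)$. Here $\mathcal E$ is the expected number of pairs $(u,x)$ with $u\in\B(t)$ such that, in the independent configuration, a selected geodesic from $v$ to $x$ has length at most $t'$ and visits some $y\in\B(t+t'+1)$.

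Let $w$ be the branch point of geodesics from $0$ to $u$ and to $y$, as in \eqref{E:tree}. We apply BK to the two outer legs, $0$ to $w$ and $y$ to $x$, and the three inner legs, $w$ to $u$, $w$ to $y$ and $v$ to $y$. If all inner legs have length at most $h$, the contribution to $\mathcal E$ is at most $C\nabla(r)G_{\beta',t}G_{\beta',t'}$. We fix $r$ so that $C\nabla(r)\le1/2$.

In the remaining case, bound all legs at the parameter $\beta$. Fix, to within $h$, the lengths $a$ and $a'$ of the legs from $w$ to $u$ and from $v$ to $y$. By \eqref{E:Gup}, the outer legs sum to at most $\ep^{-2-o(1)}\e^{\lambda(t+t'-a-a')}$. By \eqref{E:chain}, the inner legs give $\ep^{-o(1)}$ terms of the form $h^3\e^{\lambda t_\circ m}Q^{*m}(r)$. All have $m\ge4$, because one inner leg is longer than $h$. By \eqref{E:young}, a term with $m<d/\alpha$ is at most $\ep^{-o(1)}(\ep+N^{-1})$. Any other term is at most $\ep^{-o(1)}N^{-1}\e^{\lambda(a+a'+t+t')}$. Summing over the $O(\ell^2)$ choices of $a,a'$ proves the lemma.
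\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:exp}]
If $t+t'\le t_\circ$, the error term in Lemma~\ref{L:russo} is $o(\ep^{-2})$, and so it is negligible by \eqref{E:crude}. For an integer $K$, put $\beta_k:=\beta-2^{-k}\ep$, $t_k:=2^k(Kh+1)-1$ and $G^{(k)}:=G_{\beta_k,t_k}$. Integration over $[\beta_k,\beta_{k+1}]$ gives $G^{(k+1)}\ge c\ep2^{-k}(G^{(k)})^2$ as long as $t_{k+1}\le t_\circ$. Thus $a_k:=c\ep2^{-k-1}G^{(k)}$ satisfies $a_{k+1}\ge a_k^2$. By \eqref{E:crude}, $a_0\ge\e$ if $K$ is a large constant. So $a_k\ge\exp(2^k)$, and the largest admissible $k$ gives $\lambda\ge c\ep$.

In particular $t_\star$ is of order $\ell/\ep$, and the upper bound on $G_t$ is \eqref{E:Gup}. For the lower bound fix $\eta>0$ and let $t_\circ\le t\le(1-\eta)t_\star$. Integrate Lemma~\ref{L:russo} with $t':=t_\circ$ over $\beta'\in[\beta-1/t,\beta]$. On this interval $G_{\beta',t}\ge cG_t$ and $G_{\beta',t_\circ}\ge cG_{t_\circ}$, by Lemma~\ref{L:basic}(a). There is $\eta'=\eta'(\eta)>0$ such that the error term is negligible whenever $G_t\ge\ep^{-1+\eta'}\e^{\lambda t}$. In that case
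\[
G_{t+t_\circ+1}\ge c\,\ell^{-1}\e^{\lambda t_\circ}G_t .
\]
Start from $t=t_\circ$ and iterate. There are $O(\sqrt\ell)$ steps, with a total loss $\exp\{O(\sqrt\ell\log\ell)\}=\ep^{-o(1)}$, so the proviso holds throughout. Monotonicity in $t$ and $\eta\downarrow0$ finish the proof.
\end{proof}

\subsection{Saturation}\label{sec-5.2}
Beyond time $t_\star$ we use two pointwise bounds.

\begin{lemma}\label{L:point}
We have $P_\beta(\exists y\colon D(0,y)=h)\le C\ep$ and $P_\beta(2h<D(0,x)<\infty)\le C\ep^2$. Moreover, for $t\ge2h$ and $x\ne0$,
\begin{equation}\label{E:jump}
g_t(x)\le C\,(t/h)^{s+1}\,|x|^{-s}\max\bigl\{G_aG_{a'}\colon a,a'\le t,\ a+a'\le t+2h\bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
We first repeat an argument of Kozma and Nachmias~\cite{KN1}. Let $\Gamma(n)$ be the supremum, over all subgraphs, of the probability that some vertex is at distance exactly $n$ from the origin. If the cluster reaches distance $3n$ and has at most $\delta n^2$ vertices, then some level in $[n,2n]$ has at most $\delta n$ vertices. Condition on the ball up to the first such level. With \eqref{E:tail} we get, for $n\le h$,
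\[
\Gamma(3n)\le\delta n\,\Gamma(n)^2+C(\delta^{-1/2}+1)/n .
\]
For $K$ large and $\delta:=1/(6K)$, the bound $\Gamma(n)\le K/n$ passes from $n$ to $3n$. So $\Gamma(h)\le C\ep$. If $2h<D(0,x)<\infty$, the balls of radius $h$ about $0$ and $x$ are disjoint and both reach distance $h$. Exploring one and then the other bounds the probability by $\Gamma(h)^2$.

Next we show that
\begin{equation}\label{E:short}
g_{2h}(y)\le C\ep^{-2}|y|^{-s}
\end{equation}
(see also~\cite{H2}). Let $\tau'$ be the two-point function at $\bc-\ep$, so that $g_{2h}\le C\tau'$ and $\sum\tau'\le C/\ep$. For $\varrho<|y|$, BK gives
\[
\tau'(y)\le\bc\sum_{|u|\le\varrho<|v|}\tau'(u)\fq(v-u)\tau'(y-v).
\]
Average over $\varrho\in[|y|/8,|y|/4]$ and separate the terms with $|y-v|<|y|/2$. Since $\alpha<1$,
\begin{equation}\label{E:alpha}
\sum_z\fq(z)\min\{|z|/r,1\}\le Cr^{-\alpha}.
\end{equation}
It follows that $f(r):=\sup_{|y|\ge r}\tau'(y)$ obeys $f(r)\le C\ep^{-2}r^{-s}+C\ep^{-1}r^{-\alpha}f(r/2)$. The last coefficient is at most $2^{-s-1}$ once $r\ge K\xi$, for a large constant $K$. For $r\le K\xi$, \eqref{E:LRtau} gives $f(r)\le C_K\ep^{-2}r^{-s}$. Induction over dyadic scales proves \eqref{E:short}.

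For \eqref{E:jump}, the case $D(0,x)\le2h$ is covered by \eqref{E:short} and $G_{2h}\ge h$. Otherwise, cut a geodesic at independent uniform times, one from each window $[ih,(i+1)h)$ with $(i+1)h\le D(0,x)$. This gives at most $t/h+1$ pieces of length at most $2h$, and one of them has displacement at least $|x|/(t/h+1)$. Suppose it lies between the windows $i$ and $i+1$. A given pair of its endpoints is chosen with probability at most $h^{-2}$. By BK and \eqref{E:short}, this case has probability at most
\[
h^{-2}\,G_{(i+1)h}\,G_{t-(i+1)h}\cdot C\ep^{-2}(t/h)^s|x|^{-s}.
\]
For the first or the last piece, the prefactor is instead $h^{-1}G_t\le h^{-2}G_{2h}G_t$. Summing over the pieces gives \eqref{E:jump}.
\end{proof}

Define $W$ on $[0,\infty)$ by
\begin{equation}
W(t):=\frac{\alpha\log N}{d-\alpha}+\lambda t\quad\text{for }t\le t_\star,\qquad W(2t):=\gamma^{-1}W(t)\quad\text{for }t\ge t_\star/2 .
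\end{equation}
The two formulas agree at $t_\star$, where $W(t_\star)=d\log N/(2d-s)$. The slope gets multiplied by $1/(2\gamma)<1$ at each point $2^nt_\star$, $n\ge0$, so $W$ is increasing and concave. For large $r$, for $t\ge t_\star$ and for $\eta\in(0,1)$,
\begin{equation}\label{E:W}
W\bigl(L_\beta(r)\bigr)=d\log r,\qquad1+c\eta\le\frac{W((1+\eta)t)}{W(t)}\le1+\eta .
\end{equation}

\begin{proposition}\label{P:vol}
Uniformly in $t\ge0$, we have $\log G_t\le\frac{2\alpha}{d-\alpha}\ell+(1+o(1))W(t)$.
\end{proposition}

\begin{proof}
Put $F(t):=\log G_t-\frac{2\alpha}{d-\alpha}\ell$. For $t\le t_\star$ the claim is \eqref{E:Gup}. For larger $t$, write the right side of \eqref{E:jump} as $J|x|^{-s}$. By Lemma~\ref{L:point},
\[
G_t\le G_{2h}+\sum_{x\ne0}\min\{C\ep^2,J|x|^{-s}\}\le C\ep^2(J/\ep^2)^{d/s}.
\]
The term $G_{2h}$ was absorbed using $J\ge\ep^{-2}$ and $4d/s>3$. In terms of $F$, this says that
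\[
F(t)\le\frac ds\bigl(F(a)+F(a')\bigr)+C\log(t/h)
\]
for some $a'\le a\le t$ with $a+a'\le t+2h$. By concavity,
\begin{equation}\label{E:concave}
\frac ds\bigl(W(a)+W(a')\bigr)\le W(t+2h)\le(1+2h/t)W(t).
\end{equation}
Let $\kappa_j$ be the larger of $1$ and the supremum of $F/W$ over $[0,(3/2)^jt_\star]$, so that $\kappa_0=1+o(1)$. Let $I_j:=((3/2)^jt_\star,(3/2)^{j+1}t_\star]$. For $t\in I_j$ we have $a'\le(3/2)^jt_\star$. Hence $F(a')\le\kappa_jW(a')$, while $F(a)\le\kappa_jW(a)+(\kappa_{j+1}-\kappa_j)W(t)$. This gives
\[
\Bigl(1-\frac ds\Bigr)(\kappa_{j+1}-\kappa_j)\le\kappa_j\sup_{t\in I_j}\Bigl(\frac{2h}t+\frac{C\log(t/h)}{W(t)}\Bigr).
\]
Since $t_\star/h$ is of order $\ell$ and $W(t)\ge c\ell(t/t_\star)^{1/\Delta}$, the suprema sum to $O(\ell^{-1}\log\ell)$. So $\sup_j\kappa_j=1+o(1)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm-2}]
Take $t:=(1-\eta)L_\beta(|x|)$. By \eqref{E:jump}, Proposition~\ref{P:vol} and \eqref{E:concave},
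\[
\log g_t(x)\le(1+o(1))\frac sd\,W(t+2h)-s\log|x|+C(\ell+\log t).
\]
By \eqref{E:W}, $W(t+2h)\le(1-c\eta)d\log|x|$ for large $|x|$. So for small $\ep$ we get $g_t(x)\to0$ as $|x|\to\infty$. The probability of $\{0,x\in\CC_\infty\}$ is bounded away from zero by the Harris inequality, and the claim follows.
\end{proof}

\section{Proof of Theorem~\ref{thm-2}: upper bound}

The volume and the radius from the heuristics are
\[
V(t):=\exp\Bigl\{W(t)+\frac{s\ell}{d-\alpha}\Bigr\},\qquad R(t):=\max\bigl\{\xi,(V(t)/\ep)^{1/d}\bigr\}.
\]
A computation shows that $V(t)=\ep^{-2}\e^{\lambda t}$ for $t\le t_\star$, and that
\begin{equation}\label{E:VR}
R(2t)^s=V(t)^2\quad\text{and}\quad V(2t)=\ep R(2t)^d\qquad\text{for }t\ge t_\star/2 .
\end{equation}
Fix $\theta\in[1/2,1]$ and put $n_0:=\lfloor\theta t_\star\rfloor$ and $n_{k+1}:=2n_k+1$. Given numbers $V_k$ and $r_k$, call $x$ \emph{$k$-good} if at least $V_k$ vertices are within graph distance $n_k$ of $x$ in the graph induced on $\{y\colon|y-x|\le r_k\}$. This is an increasing event. Write $\pi_k$ for its probability.

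Suppose that $r_{k+1}\ge100r_k$, and let $Y_k$ count the $k$-good vertices $y$ with $r_{k+1}/4\le|y|\le r_{k+1}/2$. Goodness at level $k$ involves only edges of length at most $2r_k$. Condition on these edges and suppose that $0$ is $k$-good. Each $y$ counted in $Y_k$ then has an open edge between its $V_k$ vertices and those of $0$ with probability at least
\begin{equation}\label{E:link}
1-\exp\{-\beta V_k^2r_{k+1}^{-s}\}.
\end{equation}
When it does, $y$ is within graph distance $n_{k+1}$ of the origin inside the ball of radius $r_{k+1}$. We first follow this recursion for a bounded number of levels.

\begin{lemma}\label{L:levels}
For each fixed $k\ge0$ one can choose $V_k=\ep^{o(1)}V(n_k)$ and $r_k=\ep^{o(1)}R(n_k)$ so that $\pi_k\ge\ep^{1+o(1)}$.
\end{lemma}

\begin{proof}
Start with $k=0$ and write $t:=n_0$. A geodesic from $0$ that leaves the ball of radius $r$ has $\sum_e\min\{|e|/r,1\}\ge1$, where $|e|$ is the Euclidean length of its edge $e$. Locate $e$ in a time window of length $h$ and use BK, \eqref{E:alpha} and \eqref{E:Gup}. The expected number of $x\in\B(t)$ with such a geodesic is then at most
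\[
Cr^{-\alpha}\sum_{j\in h\Z\cap[0,t]}G_{j+h}G_{t-j}\le\ep^{-1-o(1)}\e^{\lambda t}(\xi/r)^\alpha .
\]
By Proposition~\ref{P:exp}, this is at most $G_t/4$ for a suitable $r=r_0=\ep^{-o(1)}\xi$. Let $X$ be the number of $x\in\B(t)\smallsetminus\B(h)$ with a geodesic inside the ball of radius $r_0$. Then $EX\ge G_t/2$, while $P_\beta(X>0)\le C\ep$ by Lemma~\ref{L:point}. Locating the branch point of two geodesics in a time window gives
\[
EX^2\le\sum_{j\in h\Z\cap[0,t]}G_{j+h}G_{t-j}^2\le\ep^{-3-o(1)}\e^{2\lambda t}.
\]
With $V_0:=EX/(2C\ep)$ we have $E[X;X\ge V_0]\ge EX/2$. By Cauchy--Schwarz, $\pi_0\ge\ep^{1+o(1)}$.

For the induction step put $r_{k+1}:=100\max\{r_k,R(n_{k+1})\}$. If $y$ and $y'$ are both $k$-good, then either these events occur disjointly or $D(y,y')\le2n_k$. By BK, Proposition~\ref{P:vol} and \eqref{E:VR},
\[
\operatorname{Var}Y_k\le Cr_{k+1}^dG_{2n_k}\le\ep^{2-o(1)}r_{k+1}^{2d}\le\ep^{-o(1)}(EY_k)^2 .
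\]
By the Paley--Zygmund and Harris inequalities, with probability at least $\ep^{1+o(1)}$ the origin is $k$-good and $Y_k\ge EY_k/2\ge\ep^{o(1)}V(n_{k+1})$. By \eqref{E:VR}, the quantity \eqref{E:link} is $\ep^{o(1)}$. So, with conditional probability at least $\ep^{o(1)}$, a fraction $\ep^{o(1)}$ of these $Y_k$ vertices is linked to the origin. This proves the claim for $k+1$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm-2}]
We may assume that $\gamma(1+\eta)<1$. Let $k_0=k_0(\eta)$ be large and take $r_{k_0}$ from Lemma~\ref{L:levels}. For $k\ge k_0$ we now use
\[
V_k:=\ep^2r_k^d\qquad\text{and}\qquad r_{k+1}:=(\ep^kV_k^2)^{1/s}.
\]
This only decreases $V_{k_0}$, so $\pi_{k_0}\ge2\ep^{3/2}$ for small $\ep$. We have $\log r_{k+1}=\gamma^{-1}\log r_k-(k+4)\ell/s$, and $W(\theta t_\star)$ is of order $\ell$. Hence
\begin{equation}\label{E:rk}
d\log r_k=\bigl(1+O(k_0\gamma^{k_0})\bigr)W(2^k\theta t_\star)\qquad\text{for all }k\ge k_0 .
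\end{equation}
In particular, $r_{k+1}/r_k\ge\ep^{-k-2}$.

Assume that $\pi_k\ge\ep^{3/2}$. Goodness has range of dependence $2r_k$. By Chebyshev's inequality, $Y_k\ge2V_{k+1}$ except with probability $Cr_k^d/(\pi_kr_{k+1}^d)\le\ep^k$. By \eqref{E:link} and the Markov inequality, the probability that $0$ is $k$-good and more than half of these vertices are not linked to it is at most $2\exp\{-\beta\ep^{-k}\}$. So the origin is $k$-good but not $(k+1)$-good with probability at most $2\ep^k$. By induction, it is $k$-good for all $k\ge k_0$ with probability at least $\ep^{3/2}$.

Call vertices with this property \emph{perfect}. They exist a.s.\ by ergodicity, and they belong to $\CC_\infty$. Thus, given $0,x\in\CC_\infty$, there are perfect $y$ and $y'$ within graph and Euclidean distance $M$ of $0$ and $x$, respectively, with a probability that tends to one as $M\to\infty$, uniformly in $x$.

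We do this simultaneously for all $\theta$ in a finite set depending only on $\eta$. The set is chosen so that every large $x$ admits $\theta$ and $k$ with
\[
1+\eta/4\le\frac{2^{k+1}\theta t_\star}{L_\beta(|x|)}\le1+\eta/2 .
\]
If $k_0$ is large, \eqref{E:W} and \eqref{E:rk} give $r_{k+1}\ge2|x|$ and $r_k\le|x|^{\gamma(1+\eta)}$ for large $|x|$. For fixed $M$ there are boundedly many choices of $y,y'$. For each of them, as in \eqref{E:link}, the probability that both are $k$-good but not linked by an edge is at most $\exp\{-\beta\ep^{-k}\}$. This tends to zero as $|x|\to\infty$. Outside the exceptional events,
\[
D(0,x)\le2M+n_{k+1}\le(1+\eta)L_\beta(|x|).
\]
Letting $|x|\to\infty$ and then $M\to\infty$ completes the proof.
\end{proof}

\end{document}
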